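\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sing}{Sing}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Regularity of stable weakly harmonic maps into spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that locally stable weakly harmonic maps from an open set of $\R^n$ into $\Sp^k$, $k\ge3$, are partially regular in every dimension, and smooth in the optimal range $n\le\min\{k,6\}$. The maps are not assumed to be stationary.
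\end{abstract}

\maketitle

\section{Introduction and main results}

This paper is about the regularity of sphere-valued harmonic maps which solve their equation only in the sense of distributions, but whose second variation is nonnegative on small balls. Throughout, $n\ge3$, $\Omega\subset\R^n$ is open and $\Sp^k$ is the unit sphere of $\R^{k+1}$. We write $\V(\omega)$ for the set of scalar or vector-valued functions of $H^1\cap L^\infty$ with compact support in the open set $\omega$.

\begin{definition}\label{def}
A map $u\in H^1_{loc}(\Omega;\Sp^k)$ is \textbf{weakly harmonic} if
\begin{equation}\label{eq}
-\Delta u=|\nabla u|^2u\qquad\text{in }\mathcal D'(\Omega).
\end{equation}
Such a map is \textbf{stable} in an open set $\omega\subset\Omega$ if\footnote{By mollification and dominated convergence, \eqref{eq} can be tested with any element of $\V(\Omega)$. For the same reason, it is enough to require \eqref{stab} for $X=\varphi-(\varphi\cdot u)u$ with $\varphi\in C_c^\infty(\omega;\R^{k+1})$.}
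\begin{equation}\label{stab}
Q(X):=\int\big(|\nabla X|^2-|\nabla u|^2|X|^2\big)\ge0
\quad\text{for all }X\in\V(\omega)\text{ with }X\cdot u=0\text{ a.e.}
\end{equation}
It is \textbf{locally stable} if $\Omega$ is covered by open sets in which it is stable.
\end{definition}

We denote by $\Sing u$ the complement in $\Omega$ of the largest open set where $u$ is smooth. Recall that a weakly harmonic map is \emph{stationary} if it is also critical for deformations of the domain, that is, if
\begin{equation}\label{stat}
\int\Big(|\nabla u|^2\operatorname{div}Y-2\sum_{i,j}(\partial_iu\cdot\partial_ju)\,\partial_iY_j\Big)=0
\qquad\text{for all }Y\in C_c^\infty(\Omega;\R^n).
\end{equation}
Condition \eqref{stat} is not part of Definition \ref{def}. Here is how local stability compares with the other usual hypotheses.

\begin{enumerate}
\item Energy minimizing maps are stable and stationary. Smooth harmonic maps are stationary, and Poincar\'e's inequality makes them stable in small balls.
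\item A weakly harmonic map of finite Morse index\footnote{The Morse index is the supremum of the dimensions of the spaces of fields $X\in\V(\Omega)$, $X\cdot u=0$, on which $Q$ is negative definite.} is locally stable, see \cite[Lemma 2.14]{KS} or Lemma \ref{lem:index} below.
\item The inequality $\int|\nabla u|^2\varphi^2\le\int|\nabla\varphi|^2$, for all scalar $\varphi\in\V(\omega)$, implies \eqref{stab}. It even forces $u$ to be minimizing, see \cite{Vi} for the resulting regularity theory. It is much stronger than \eqref{stab}: for $3\le k\le5$ it fails for the map $x/|x|:\R^{k+1}\to\Sp^k$, which is minimizing by \cite{Lin}.
\item Stability does not imply stationarity in general. Let $U:\Sp^2\to\Sp^2$ be a M\"obius transformation and let $u(x)=U(x/|x|)$, $x\in\R^3$. This map is weakly harmonic. It is stable, because $U$ minimizes the energy in its homotopy class, so that each sphere $\{|x|=r\}$ contributes a nonnegative amount to $Q$. But the left-hand side of \eqref{stat} equals $-Y(0)\cdot\int_{\Sp^2}|\nabla U|^2\theta\,d\theta$, and the last integral is not zero when $|\nabla U|^2$ is concentrated near a point (see \cite{BCL}).
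\end{enumerate}

\medskip

Weakly harmonic maps into spheres can be everywhere discontinuous \cite{Ri}. Stationary ones obey a monotonicity formula, and are smooth outside a closed $\Hs^{n-2}$-null set \cite{Ev,Be}. For maps which are both stable and stationary much more is true. After the work of Schoen and Uhlenbeck \cite{SU} on minimizers, this class was studied by Hong and Wang \cite{HW} and by Lin and Wang \cite{LW} (see also \cite{Hsu,KS}), and the sharp result was recently reached by X.~Li. Set
\[
n_k:=\min\{k,6\}.
\]

\begin{thmx}[\cite{LW} for $k\le5$ and $k\ge10$, \cite{Li} for $6\le k\le9$]\label{th:A}
Let $k\ge3$ and let $u:\Omega\to\Sp^k$ be a stable and stationary harmonic map. Then $\Sing u$ is empty if $n\le n_k$, and has Hausdorff dimension at most $n-n_k-1$ otherwise.
\end{thmx}

This theory uses \eqref{stat} from its first step, the small energy regularity theorem. To our knowledge, it was left open whether a stable weakly harmonic map, even from the three-dimensional ball into $\Sp^3$, must have a single point of continuity. We show that, for $k\ge3$, stationarity is needed neither for partial regularity nor for smoothness up to the optimal dimension.

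\medskip

The mechanism is easiest to see in the following classification result.

\begin{theorem}\label{th:constant}
Let $k\ge3$, $p\in\Sp^k$ and let $\Omega$ be bounded. If $u\in H^1(\Omega;\Sp^k)$ is weakly harmonic, stable in $\Omega$ and $u-p\in H^1_0(\Omega)$, then $u\equiv p$.
\end{theorem}

\begin{remark}
Nothing is assumed on the shape or the smoothness of $\Omega$. In the proof, the difference of the two solutions $u$ and $p$ is used as a test function in the equation and in a consequence of \eqref{stab}. For scalar equations $-\Delta u=f(u)$ with $f$ convex, Dupaigne and Farina \cite{DF} use this technique to compare $H^1$ solutions, on their way to the smoothness of nonnegative locally stable solutions when $f\ge0$ and $n\le9$.
\end{remark}

A localized form of the same computation gives partial regularity in every dimension.

\begin{theorem}\label{th:partial}
There exist $\eps,\kappa>0$, depending only on $n$, with the following property. Let $k\ge3$ and let $u\in H^1_{loc}(\Omega;\Sp^k)$ be weakly harmonic.
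\begin{enumerate}
\item If $u$ is stable in $B_r(x)\subset\Omega$ and $r^{-n}\int_{B_r(x)}|u-p|^2\le\eps$ for some $p\in\Sp^k$, then $u$ is smooth in $B_{r/2}(x)$.
\item If $u$ is locally stable, then $\Sing u$ has Hausdorff dimension at most $n-2-\kappa$.
\end{enumerate}
\end{theorem}

Up to and including the first dimension in which singularities occur, we can go further and derive \eqref{stat} from stability.

\begin{theorem}\label{th:stationary}
Let $k\ge3$ and $n\le n_k+1$. Then every locally stable weakly harmonic map $u\in H^1_{loc}(\Omega;\Sp^k)$ is stationary.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The restriction $k\ge3$ is necessary in Theorem \ref{th:stationary} and in item (1) of Theorem \ref{th:partial}. Indeed, as $U$ concentrates, the maps of example (4) are stable, singular and not stationary, and they come arbitrarily close to constants in $L^2(B_1)$.
\item We do not settle whether Theorem \ref{th:stationary} extends to $n>n_k+1$. In those dimensions our bound on the singular set is that of Theorem \ref{th:partial}, which is weaker than the bound of Theorem \ref{th:A} for stationary maps.
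\end{enumerate}
\end{remark}

Theorems \ref{th:stationary} and \ref{th:A} lead to our main result.

\begin{theorem}\label{th:smooth}
Let $k\ge3$ and let $u\in H^1_{loc}(\Omega;\Sp^k)$ be a locally stable weakly harmonic map, for instance one of finite Morse index.
\begin{enumerate}
\item If $n\le\min\{k,6\}$, then $u\in C^\infty(\Omega)$.
\item If $n=\min\{k,6\}+1$, then $\Sing u$ has no accumulation point in $\Omega$.
\end{enumerate}
\end{theorem}

\begin{remark}
The range in item (1) is optimal for every $k\ge3$. The map $x/|x|:\R^{n_k+1}\to\Sp^{n_k}\subset\Sp^k$ is singular and stable, by \cite{Lin} if $k\le6$ and by Hardy's inequality if $k\ge6$.
\end{remark}

Except when $n=6$ and $6\le k\le10$, item (1) has a short direct proof, which uses neither Theorem \ref{th:A} nor blow-up arguments and comes with a universal estimate.

\begin{theorem}\label{th:holder}
Assume that $3\le n\le5$ and $k\ge n$, or that $n=6$ and $k\ge11$. Then
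\[
\gamma:=\frac n2\sqrt{\frac{k-2}{2(k-1)}}-\frac{n-2}2\in(0,1),
\]
and every weakly harmonic map $u:B_1\to\Sp^k$ which is stable in $B_1$ satisfies
\begin{equation}\label{holder}
|u(x)-u(y)|\le C(n,k)\,|x-y|^\gamma\qquad\text{for all }x,y\in B_{1/2}.
\end{equation}
In particular, a weakly harmonic map $\R^n\to\Sp^k$ which is stable in $\R^n$ is constant.
\end{theorem}

\begin{remark}
The usual way to exploit \eqref{stab} is to test it with the conformal fields of $\Sp^k$, see \cite{Le,SU,HW}. We subtract from these fields infinitesimal rotations of the target whose coefficients depend on the distance to a point. The error created by the variable coefficients integrates to zero, by the classical conservation law for sphere-valued harmonic maps (see \cite{He}). The outcome is Proposition \ref{prop:radial}, a Caccioppoli inequality in which the constant subtracted from $u$ can be chosen freely on each sphere. It replaces the monotonicity formula in all that follows.

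The passage from a Caccioppoli-type inequality to partial regularity follows a classical scheme, see \cite{HKL}. Radial power weights in the stability inequality were used in \cite{CFRS} to obtain H\"older estimates for smooth stable solutions of scalar equations.
\end{remark}

\section{Proofs}\label{S2}

We use the notation
\[
E(x,r):=r^{2-n}\int_{B_r(x)}|\nabla u|^2,\qquad \sigma:=|\Sp^{n-1}|,\qquad \Lambda:=\frac k{k-2}\le3,
\]
\[
h:=\frac{n-2}2,\qquad \beta_0:=\frac n2\sqrt{\frac{k-2}{2(k-1)}}.
\]
The average over $\Sp^{n-1}$ is denoted by $\av{\cdot}$. To a map $U\in H^1(\Sp^{n-1};\Sp^k)$ we associate
\begin{equation}\label{quantities}
\begin{gathered}
a:=\av U,\qquad \rho:=|a|,\qquad v:=\av{|U-a|^2}=1-\rho^2,\\
P:=\av{(a\cdot(U-a))^2},\qquad S:=\av{|\nabla_\theta U|^2}.
\end{gathered}
\end{equation}
The Cauchy--Schwarz and Poincar\'e inequalities give
\begin{equation}\label{trivial}
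P\le\rho^2v,\qquad v+v^2+P\le2v,\qquad S\ge(n-1)v.
\end{equation}
For $u\in H^1(B_1;\Sp^k)$ we take $U(t,\theta)=u(e^{-t}\theta)$, so that the quantities \eqref{quantities} become functions of $t>0$, defined almost everywhere.

The lemmas and propositions invoked below are proved in Section \ref{S3}, independently of the theorems.

\medskip

\noindent{\bf Proof of Theorem \ref{th:constant}.}
Every element of $H^1_0(\Omega)\cap L^\infty$ is the limit, in $H^1$ and almost everywhere, of a uniformly bounded sequence in $\V(\Omega)$. Since $u\in H^1(\Omega)$, dominated convergence allows us to use such elements in \eqref{eq} and in Lemma \ref{lem:basic}. Let $w=u-p$ and $\zeta=u\cdot w=1-u\cdot p$. Testing \eqref{eq} with $w$ and with $\zeta p$, we find
\[
\int_\Omega|\nabla u|^2=\int_\Omega|\nabla u|^2\zeta,
\qquad
-\int_\Omega|\nabla\zeta|^2=\int_\Omega|\nabla u|^2(1-\zeta)\zeta .
\]
Hence $\int_\Omega(|\nabla u|^2\zeta^2-|\nabla\zeta|^2)=\int_\Omega|\nabla u|^2$, and \eqref{basic} reads
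\[
(k-1)\int_\Omega|\nabla u|^2\le\int_\Omega|\nabla u|^2 .
\]
As $k\ge3$, we get $\nabla w=0$, and so $w=0$. \hfill\qed

\bigskip

\noindent{\bf Proof of Theorem \ref{th:partial}.}
In this proof all constants depend only on $n$.

\smallskip

\emph{Step 1. There exist $\tau\in(0,1/4)$ and $\eps_1\in(0,1)$ such that, if $u$ is stable in a neighborhood of $\overline{B_r(x)}$ and $E(x,r)\le\eps_1$, then $E(x,\tau r)\le\frac12E(x,r)$.}

By scaling, we take $x=0$, $r=1$ and we write $E=E(0,1)$. Let $H$ be the $\R^{k+1}$-valued harmonic function in $B_1$ with $f:=u-H\in H^1_0(B_1)$. Then
\[
\int_{B_1}|\nabla H|^2+\int_{B_1}|\nabla f|^2=E,\qquad \sup_{B_{1/2}}|\nabla H|^2\le CE .
\]
Let $\varphi\in H^1_0(B_1)$ solve $-\Delta\varphi=f/|f|$, the right-hand side being $0$ where $f=0$. The maximum principle, applied to $\varphi\cdot e$ for every unit vector $e$, gives $|\varphi|\le1$. Testing \eqref{eq} with $\varphi$ extended by zero, we obtain
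\[
\int_{B_1}|f|=\int_{B_1}\nabla f:\nabla\varphi=\int_{B_1}\nabla u:\nabla\varphi=\int_{B_1}|\nabla u|^2\,u\cdot\varphi\le E .
\]
By the H\"older and Sobolev inequalities,
\[
\int_{B_1}|f|^2\le\|f\|_{L^1}^{\frac4{n+2}}\,\|f\|_{L^{2n/(n-2)}}^{\frac{2n}{n+2}}\le CE^{1+\frac2{n+2}} .
\]
Let $p$ be a point of $\Sp^k$ nearest to $H(0)$, so that $|u-p|\le2|u-H(0)|$. The Caccioppoli inequality \eqref{cacc} yields
\[
E(0,\tau)\le40\,\tau^{-n}\int_{B_{2\tau}}|u-H(0)|^2\le C\big(\tau^2+\tau^{-n}E^{\frac2{n+2}}\big)E .
\]
It remains to choose first $\tau$ and then $\eps_1$ small.

\smallskip

\emph{Step 2. Proof of item} (1). Let $\eps_0=2^{2-n}\eps_1$. Suppose that $u$ is stable in a neighborhood of $\overline{B_r(x)}$ and that $E(x,r)\le\eps_0$. For every $y\in B_{r/2}(x)$ we have $E(y,r/2)\le\eps_1$, hence $E(y,\tau^jr/2)\le2^{-j}\eps_1$ for all $j\ge0$. By Morrey's lemma, $u$ is H\"older continuous near $x$. Continuous weakly harmonic maps are smooth (see \cite{LWbook}). We have thus proved that
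\begin{equation}\label{lower}
x\in\Sing u\ \text{ and $u$ stable in a neighborhood of }\overline{B_r(x)}\quad\Longrightarrow\quad E(x,r)>\eps_0 .
\end{equation}
Under the assumption of item (1), inequality \eqref{cacc} gives $E(y,r/8)\le10\cdot8^n\eps$ for every $y\in B_{r/2}(x)$. So item (1) holds with $\eps=8^{-n}\eps_0/10$.

\smallskip

\emph{Step 3. Proof of item} (2). The statement is local and scale invariant, so we may assume that $u$ is stable in $B_4$ and consider $K=\Sing u\cap\overline{B_{1/2}}$. For $x\in K$ and $\delta\in(0,1)$, \eqref{lower} and Fubini's theorem give
\[
\eps_0\log\frac1\delta\le\int_\delta^1E(x,r)\frac{dr}r\le\frac1{n-2}\int_{B_1(x)}\frac{|\nabla u(y)|^2}{\max\{|y-x|,\delta\}^{n-2}}\,dy .
\]
We apply Lemma \ref{lem:frostman} with $\Theta=(n-2)\eps_0/\sigma$. If $0\le d<n-2$ and $\Hs^d(K)>0$, it gives $n-2-d\ge4\eps_0/(3\sigma)$. Item (2) follows with $\kappa=\min\{1,4\eps_0/(3\sigma)\}$. \hfill\qed

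\bigskip

\noindent{\bf Proof of Theorem \ref{th:stationary}.}
By a partition of unity and scaling, we may assume that $u$ is stable in $B_4$ and prove \eqref{stat} for $Y$ supported in $B_{1/2}$. Set $K=\Sing u\cap\overline{B_{1/2}}$, and note that $n\le7$. We show that each point of $K$ carries so much energy, on average over the scales, that stability forces $\Hs^{n-3}(K)=0$.

\smallskip

\emph{Step 1. A lower bound for the energy at a singular point.} Fix $x\in K$ and consider the functions of $t$ given by \eqref{quantities} for the map $u(x+\cdot)$. We claim that
\[
\beta(t):=\beta_0\big(1+c\,\rho(t)^2\big),\qquad c:=\frac{19}{100},
\]
satisfies assumption \eqref{admissible} of Proposition \ref{prop:decay}. This is obvious where $v=0$. Where $v>0$, let $D$ be as in Lemma \ref{lem:sphere} and set
\[
\xi:=\frac{\rho^2v-P}{2v}\in\Big[0,\frac12\Big],\qquad \lambda:=\frac{5D}{8v}\ge0 .
\]
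Then $v+v^2+P=2v(1-\xi)$, and the second inequality in \eqref{sphere} means that $\xi+\lambda\ge\frac5{12}\rho^2$. Since $2c+c^2=0.4161<\frac5{12}$, we have $(\beta/\beta_0)^2\le1+\xi+\lambda$. Therefore
\[
\frac{k-1}{k-2}\,\beta^2(v+v^2+P)\le\frac{n^2}4\,v\,(1+\xi+\lambda)(1-\xi)\le\frac{n^2}4\,v\,(1+\lambda)=\frac{n^2}4v+\frac{5n^2}{32}D .
\]
Now $n^2/4=n-1+h^2$, and $5n^2/32\le n+1$ for $n\le7$. By the first inequality in \eqref{sphere}, the right-hand side is at most $S+h^2v$. This proves the claim.

Proposition \ref{prop:decay} and \eqref{lower} now give $\int_1^L(\beta-h)\,dt\le C$ for all $L\ge1$, with $C$ independent of $x$ and $L$. As $S\ge(n-1)(1-\rho^2)$, it follows that
\[
\int_1^LS\,dt\ge\Theta L-C',\qquad\text{where}\quad\Theta:=(n-1)\Big(1-\frac{h/\beta_0-1}{c}\Big)
\]
and $C'=C'(n,k)$. Taking $\delta=e^{-L}$ and returning to Cartesian coordinates, we obtain \eqref{density} with this value of $\Theta$.

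\smallskip

\emph{Step 2. We have $\Hs^{n-3}(K)=0$.} By Lemma \ref{lem:frostman} with $d=n-3$, it is enough to check that $\Theta>\Lambda(n-2)/4$, that is,
\begin{equation}\label{numerical}
\frac h{\beta_0}<1+c\,(1-v_*),\qquad v_*:=\frac{k(n-2)}{4(k-2)(n-1)} .
\end{equation}
For fixed $n$, both $h/\beta_0$ and $v_*$ decrease with $k$. So only the smallest admissible $k$ has to be considered:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccc}
(n,k)&(3,3)&(4,3)&(5,4)&(6,5)&(7,6)\\ \hline
(h/\beta_0)^2&4/9&1&27/25&32/27&125/98\\
v_*&3/8&1/2&3/8&1/3&5/16
\end{array}
\]
In the first four cases, $h/\beta_0\le\sqrt{32/27}<1.09<1+\frac c2$. In the last one, $\sqrt{125/98}<1.13<1+\frac{11}{16}c$. Thus \eqref{numerical} holds.

\smallskip

\emph{Step 3. Conclusion.} If $n=3$, then $K$ is empty and we are done. Otherwise, given $\eta\in(0,1/4)$, cover $K$ by finitely many open balls $B_{r_i}(x_i)$ with $x_i\in K$, $r_i<\eta$ and $\sum_ir_i^{n-3}<\eta$. Let $\chi_i$ be equal to $1$ in $B_{r_i}(x_i)$ and to $0$ outside $B_{2r_i}(x_i)$, with $0\le\chi_i\le1$ and $|\nabla\chi_i|\le1/r_i$. Set $\chi=\max_i\chi_i$.

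The Lipschitz field $(1-\chi)Y$ has compact support in the set where $u$ is smooth, so \eqref{stat} holds for it. Moreover $\int_{B_{2r_i}(x_i)}|\nabla u|^2\le Cr_i^{n-2}$, by \eqref{scalar} with a standard cut-off function. Hence the left-hand side of \eqref{stat} is bounded in absolute value by
\[
C\int|\nabla u|^2|\nabla(\chi Y)|\le C\|Y\|_{C^1}\sum_i\frac1{r_i}\int_{B_{2r_i}(x_i)}|\nabla u|^2\le C\|Y\|_{C^1}\,\eta .
\]
We conclude by letting $\eta\to0$. \hfill\qed

\bigskip

\noindent{\bf Proof of Theorem \ref{th:smooth}.}
The map $u$ is stationary by Theorem \ref{th:stationary}. Item (1) then follows from Theorem \ref{th:A}, applied in the balls where $u$ is stable.

For item (2) we use the standard blow-up argument. Suppose that $0\in\Omega$ is the limit of singular points $x_j\ne0$, and set $u_j(x)=u(|x_j|x)$. In any fixed ball, for $j$ large, these maps are stable and stationary, and their energies are bounded by \eqref{scalar}. Bounded sequences of stable stationary harmonic maps into $\Sp^k$, $k\ge3$, are relatively compact in the strong topology of $H^1_{loc}$, see \cite{HW}. So a subsequence converges strongly to a stable stationary map $u_\infty:\R^n\to\Sp^k$, which is $0$-homogeneous by the monotonicity formula (see \cite{LWbook}).

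We may assume that $x_j/|x_j|\to\theta_0$. By \eqref{lower} and strong convergence, $r^{2-n}\int_{B_r(\theta_0)}|\nabla u_\infty|^2\ge\eps_0$ for every $r>0$. Hence $\theta_0\in\Sing u_\infty$, and $\Sing u_\infty$ contains a half-line. This contradicts Theorem \ref{th:A}, according to which its dimension is zero. \hfill\qed

\bigskip

\noindent{\bf Proof of Theorem \ref{th:holder}.}
We have $\gamma=\beta_0-h<1$. The condition $\gamma>0$ is equivalent to $k(n-2)^2<4(k-2)(n-1)$, which holds for the listed values of $n$ and $k$. By \eqref{trivial},
\[
\frac{k-1}{k-2}\,\beta_0^2\,(v+v^2+P)\le\frac{n^2}4v\le S+h^2v ,
\]
so the constant function $\beta=\beta_0$ always satisfies \eqref{admissible}. Applying Proposition \ref{prop:decay} to $y\mapsto u(x+y/8)$, we obtain $E(x,r)\le Cr^{2\gamma}$ for all $x\in B_{3/4}$ and $r\le1/(8e)$. Since $|u|=1$, Morrey's lemma gives \eqref{holder}. If $u$ is stable in $\R^n$, we apply \eqref{holder} to $u(R\,\cdot)$ and let $R\to\infty$. \hfill\qed

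\section{Auxiliary results}\label{S3}

We collect here the inequalities on which Section \ref{S2} relies. The notation is the same, and $k\ge3$.

\begin{lemma}\label{lem:basic}
Let $u$ be weakly harmonic and stable in $\omega$. For every $\R^{k+1}$-valued $w\in\V(\omega)$, the function $\zeta=u\cdot w$ satisfies
\begin{equation}\label{basic}
(k-1)\int\big(|\nabla u|^2\zeta^2-|\nabla\zeta|^2\big)\le\int|\nabla w|^2 .
\end{equation}
In particular, for every scalar $\varphi\in\V(\omega)$,
\begin{equation}\label{scalar}
\int|\nabla u|^2\varphi^2\le\Lambda\int|\nabla\varphi|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $(e_i)$ be the canonical basis of $\R^{k+1}$ and set $X_i=\zeta e_i-u_iw$. These fields belong to $\V(\omega)$ and are orthogonal to $u$. Using $\sum_iu_iw_i=\zeta$, $|u|=1$ and $\sum_iu_i\nabla u_i=0$, we find
\[
\sum_i|X_i|^2=(k-1)\zeta^2+|w|^2,\qquad
\sum_i|\nabla X_i|^2=(k-1)|\nabla\zeta|^2+|\nabla w|^2+|\nabla u|^2|w|^2 .
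\]
So $\sum_iQ(X_i)\ge0$ is exactly \eqref{basic}. The choice $w=\varphi u$ gives the well-known inequality \eqref{scalar}, see \cite{SU,HW}.
\end{proof}

In the next statement, no derivative of $q$ appears.

\begin{proposition}\label{prop:radial}
Let $u$ be weakly harmonic and stable in a neighborhood $\omega$ of $\overline{B_R}$. Let $\alpha:[0,\infty)\to\R$ be Lipschitz, with $\alpha=0$ on $[R,\infty)$, and let $q:(0,R)\to\R^{k+1}$ be bounded and measurable. Then, with $\alpha$, $\alpha'$ and $q$ evaluated at $r=|x|$,
\begin{equation}\label{radial}
(k-2)\int_{B_R}\big(\alpha^2|\nabla u|^2-2\alpha\alpha'\,q\cdot\partial_ru\big)\le\int_{B_R}(\alpha')^2\,m(u,q),
\end{equation}
where
\[
m(u,q):=k(1-u\cdot q)^2+|q|^2-(u\cdot q)^2 .
\]
In particular, for $0<r\le R/2$ and $p\in\Sp^k$,
\begin{equation}\label{cacc}
\int_{B_r}|\nabla u|^2\le\frac{10}{r^2}\int_{B_{2r}}|u-p|^2 .
\end{equation}
\end{proposition}

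\begin{proof}
Set $b(r)=-\int_r^R\alpha'q$ for $r\le R$, and $b(r)=0$ for $r>R$. We regard $\alpha$ and $b$ as radial Lipschitz functions on $\R^n$, and we apply Lemma \ref{lem:basic} to
\[
w=\alpha u-b,\qquad \zeta=\alpha-s,\qquad\text{where } s:=u\cdot b .
\]
Let $Z:=\sum_ju_j\nabla b_j$ and $J:=\alpha^2|\nabla u|^2-2\alpha\,\nabla u:\nabla b$. Expanding the square gives
\begin{equation}\label{r1}
|\nabla w|^2=|\nabla\alpha-Z|^2+|\nabla b|^2-|Z|^2+J .
\end{equation}
For a scalar $f\in\V(\omega)$, we test \eqref{eq} with $fb$. Since $\sum_ib_i\nabla u_i=\nabla s-Z$, we get
\begin{equation}\label{r2}
\int\big(\nabla f\cdot\nabla s-|\nabla u|^2fs\big)=\int\big(\nabla f\cdot Z-f\,\nabla u:\nabla b\big).
\end{equation}
For $f=s$, the integrand on the right equals
\[
|Z|^2+\sum_{i,j}b_i\nabla b_j\cdot(u_j\nabla u_i-u_i\nabla u_j).
\]
Because $b$ is radial, $b_i\nabla b_j=\nabla F_{ij}$, where $F_{ij}(x)=-\int_{|x|}^\infty b_ib_j'$ belongs to $\V(\omega)$. Testing \eqref{eq} with $F_{ij}(u_je_i-u_ie_j)$ gives the conservation law
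\[
\int\nabla F_{ij}\cdot(u_j\nabla u_i-u_i\nabla u_j)=0 .
\]
Hence $\int(|\nabla s|^2-|\nabla u|^2s^2)=\int|Z|^2$. Together with \eqref{r2} for $f=\alpha$, this yields
\begin{equation}\label{r3}
\int\big(|\nabla u|^2\zeta^2-|\nabla\zeta|^2\big)=\int\big(J-|\nabla\alpha-Z|^2\big).
\end{equation}
Inserting \eqref{r1} and \eqref{r3} in \eqref{basic}, we obtain
\[
(k-2)\int J\le\int\big(k|\nabla\alpha-Z|^2+|\nabla b|^2-|Z|^2\big).
\]
This is \eqref{radial}, since $\nabla b_j=\alpha'q_j\,x/|x|$.

Now take $q\equiv p\in\Sp^k$ and write $z=u\cdot p$. Then
\[
m(u,p)=(1-z)\big(k(1-z)+1+z\big)\le2k(1-z)=k|u-p|^2 ,
\]
and $|p\cdot\partial_ru|=|(p-u)\cdot\partial_ru|\le|u-p|\,|\nabla u|$. By \eqref{radial} and Young's inequality,
\[
\frac12\int\alpha^2|\nabla u|^2\le(2+\Lambda)\int(\alpha')^2|u-p|^2 .
\]
We get \eqref{cacc} by taking $\alpha$ equal to $1$ on $[0,r]$, to $0$ on $[2r,\infty)$ and affine in between.
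\end{proof}

We now choose for $q$ the spherical mean of $u$, and we let the weight $\alpha$ depend on the solution.

\begin{proposition}\label{prop:decay}
Let $u$ be weakly harmonic and stable in $B_2$. Let $\beta:(1,\infty)\to[0,\infty)$ be a bounded measurable function such that
\begin{equation}\label{admissible}
\frac{k-1}{k-2}\,\beta^2\,(v+v^2+P)\le S+h^2v\qquad\text{for a.e. }t>1 .
\end{equation}
Then, for a constant $C$ depending only on $n$,
\[
E(0,e^{-L})\le C\exp\Big(-2\int_1^L(\beta-h)\,dt\Big)\qquad\text{for all }L\ge1 .
\]
\end{proposition}

\begin{proof}
In this proof, primes denote derivatives with respect to $t=\log(1/r)$. Let $T=\av{|\partial_tU|^2}$. The functions $a$ and $v$ belong to $H^1_{loc}(0,\infty)$, and $v'=-2a\cdot a'=2\av{(U-a)\cdot\partial_tU}$. In particular,
\begin{equation}\label{vprime}
|v'|\le2\sqrt{vT}.
\end{equation}
The function $U\cdot a$ has mean $\rho^2$ and variance $P$ on $\Sp^{n-1}$. Therefore
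\[
\av{m(U,a)}=k(v^2+P)+\rho^2v-P=v+(k-1)(v^2+P).
\]
Setting $M=\av{m(U,a)}/(k-2)$ and recalling \eqref{trivial}, we get
\begin{equation}\label{M}
v+M=\frac{k-1}{k-2}\,(v+v^2+P)\le4 .
\end{equation}

Define $\alpha$ as a function of $t$ by
\[
\alpha=0\ \text{ for }t\le0,\qquad \alpha=t\ \text{ for }0\le t\le1,\qquad \alpha=\exp\int_1^{\min\{t,L\}}\beta\ \text{ for }t\ge1 .
\]
As a function of $r$, it is Lipschitz and vanishes for $r\ge1$. With $R=1$ and $q=a$, inequality \eqref{radial} becomes
\begin{equation}\label{oneD}
\int_0^\infty\big[\alpha^2(S+T)+\alpha\alpha'v'-(\alpha')^2M\big]e^{-2ht}\,dt\le0 .
\end{equation}
Let $g=\alpha e^{-ht}$. We split the integral into three parts.

On $(0,1)$, the bracket is at least $-(v+M)\ge-4$, by \eqref{vprime} and \eqref{M}.

The integral over $(L,\infty)$ equals $\sigma^{-1}g(L)^2E(0,e^{-L})$.

On $(1,L)$ we have $\alpha'=\beta\alpha$ and $(g^2v)'=g^2\big(v'+2(\beta-h)v\big)$. Also, $T+(\beta-h)v'\ge-(\beta-h)^2v$ by \eqref{vprime}. So the integrand satisfies
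\begin{align*}
g^2\big[S+T+\beta v'-\beta^2M\big]
&\ge g^2\big[S-(\beta-h)^2v-2h(\beta-h)v-\beta^2M\big]+h(g^2v)'\\
&=g^2\big[S+h^2v-\beta^2(v+M)\big]+h(g^2v)'\\
&\ge h(g^2v)',
\end{align*}
by \eqref{admissible} and \eqref{M}. The integral over $(1,L)$ is thus at least $-hg(1)^2=-he^{-2h}\ge-1$.

Altogether, \eqref{oneD} gives $g(L)^2E(0,e^{-L})\le5\sigma$. Since $g(L)=e^{-h}\exp\int_1^L(\beta-h)$, the proof is complete.
\end{proof}

The bounds in \eqref{trivial} are enough for Theorem \ref{th:holder}. For Theorem \ref{th:stationary} we used that the bounds on $P$ and on $S$ cannot both be nearly attained when $0<\rho<1$. This comes from the constraint $|U|=1$.

\begin{lemma}\label{lem:sphere}
Let $3\le n\le7$ and $U\in H^1(\Sp^{n-1};\Sp^k)$. Let $D$ be the mean square of the projection of $U$ onto the spherical harmonics of degree at least $2$. Then
\begin{equation}\label{sphere}
S\ge(n-1)v+(n+1)D,\qquad P\le\frac54D+\frac16\rho^2v .
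\end{equation}
\end{lemma}

\begin{proof}
The first two positive eigenvalues of $\Sp^{n-1}$ are $n-1$ and $2n$. Hence $S\ge(n-1)(v-D)+2nD$, which is the first inequality. For the second one we may assume that $0<\rho<1$, since $P=0$ otherwise. We prove two preliminary bounds.

Write $U=a+U_++U_-$, where $U_+$ is even with zero mean and $U_-$ is odd. Then $\av{|U_+|^2}\le D$ and $|U_-|\le1$. The identity $|U(\theta)|=|U(-\theta)|$ means that $a\cdot U_-=-U_+\cdot U_-$. Consequently,
\begin{equation}\label{s1}
P=\av{(a\cdot U_+)^2}+\av{(U_+\cdot U_-)^2}\le(1+\rho^2)D .
\end{equation}

Next, let $y=1-U\cdot a/\rho$. This function is nonnegative, with mean $1-\rho$ and variance $P/\rho^2$, and its part of degree at least $2$ has mean square at most $D$. After a rotation, its part of degree $1$ is a multiple of $\theta_1$, with mean square $n\av{y\theta_1}^2$. The function $n\theta_1^2-1$ is a spherical harmonic of degree $2$, with mean square $2(n-1)/(n+2)\le4/3$. Using the Cauchy--Schwarz inequality twice, and then Young's inequality,
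\[
n\av{y\theta_1}^2\le\av y\,\av{y\,n\theta_1^2}\le(1-\rho)\Big(1-\rho+\sqrt{4D/3}\Big)\le\frac53(1-\rho)^2+\frac12D .
\]
Therefore
\begin{equation}\label{s2}
\frac P{\rho^2}\le\frac53(1-\rho)^2+\frac32D .
\end{equation}

If $P\le\frac32D$, then $P=\frac56P+\frac16P\le\frac54D+\frac16\rho^2v$ by \eqref{trivial}. If $P>\frac32D$, then \eqref{s2} gives $Pv/\rho^2\le\frac53(1-\rho)^2$, that is,
\[
P\le\frac53\,\frac{\rho^2v}{(1+\rho)^2}.
\]
By \eqref{s1}, and since $4\rho^2-1\le3\rho^2$ and $(1+\rho^2)(1+\rho)^2\ge8\rho^2$,
\[
P-\frac54D\le\frac{4\rho^2-1}{4(1+\rho^2)}\,P\le\frac54\,\frac{\rho^2}{(1+\rho^2)(1+\rho)^2}\,\rho^2v\le\frac5{32}\rho^2v\le\frac16\rho^2v .\qedhere
\]
\end{proof}

The next lemma turns a lower bound for the energy at each point of a set into an upper bound for the dimension of that set.

\begin{lemma}\label{lem:frostman}
Let $u$ be weakly harmonic and stable in $B_4$, and let $K\subset\overline{B_{1/2}}$ be compact. Assume that there are constants $\Theta$ and $C_0$ such that
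\begin{equation}\label{density}
\frac1\sigma\int_{B_1(x)}\frac{|\nabla u(y)|^2}{\max\{|y-x|,\delta\}^{n-2}}\,dy\ge\Theta\log\frac1\delta-C_0
\end{equation}
for all $x\in K$ and $\delta\in(0,1/e)$. If $0\le d<n-2$ and $\Hs^d(K)>0$, then
\[
\Theta\le\frac\Lambda4(n-2)(n-2-d).
\]
\end{lemma}

\begin{proof}
Below, $C$ denotes constants independent of $\delta$. By Frostman's lemma \cite[Theorem 8.8]{Ma}, there is a probability measure $\mu$ on $K$ such that $\mu(B_r(y))\le Cr^d$ for every ball (a Dirac mass will do if $d=0$). Set
\[
G(y)=\int\max\{|y-x|,\delta\}^{2-n}\,d\mu(x)=(n-2)\int_\delta^\infty\mu(B_r(y))\,r^{1-n}\,dr .
\]
This function is Lipschitz, $G\le C\delta^{-(n-2-d)}$ everywhere, $G\ge4^{2-n}$ in $B_3$, and $G+|\nabla G|\le C$ outside $B_2$. Moreover $-\Delta G=(n-2)\sigma\mu_\delta$, where $\mu_\delta$ is the convolution of $\mu$ with the uniform probability measure on $\partial B_\delta$. It is supported in $B_1$.

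Fix $\eta\in C_c^\infty(B_3)$ with $\eta=1$ in $B_2$. Testing the equation for $G$ with $\eta\log G$ gives
\[
\int_{B_2}\frac{|\nabla G|^2}G\le(n-2)\sigma\int\log G\,d\mu_\delta+C\le(n-2)(n-2-d)\,\sigma\log\frac1\delta+C .
\]
On the other hand, we integrate \eqref{density} with respect to $\mu$ and use \eqref{scalar} with $\varphi=\eta\sqrt G$:
\[
\sigma\Theta\log\frac1\delta-C\le\int_{B_2}|\nabla u|^2G\le\frac\Lambda4\int_{B_2}\frac{|\nabla G|^2}G+C .
\]
It remains to divide by $\sigma\log(1/\delta)$ and let $\delta\to0$.
\end{proof}

For completeness, we end with the standard argument behind example (2) of the introduction. It does not use \eqref{stat}.

\begin{lemma}\label{lem:index}
A weakly harmonic map $u\in H^1_{loc}(\Omega;\Sp^k)$ of finite Morse index is locally stable.
\end{lemma}

\begin{proof}
Suppose that $u$ is stable in no ball centered at some $x_0\in\Omega$. Given a small $r>0$, pick $X\in\V(B_r(x_0))$ with $X\cdot u=0$ and $Q(X)<0$. Let $\eta_\delta$ be equal to $0$ in $B_\delta(x_0)$ and to $1$ outside $B_{2\delta}(x_0)$, with $0\le\eta_\delta\le1$ and $|\nabla\eta_\delta|\le1/\delta$. Since $X$ is bounded and $n\ge3$, we have $Q(\eta_\delta X)\to Q(X)$ as $\delta\to0$. So $Q$ is negative on a field supported in $B_r(x_0)\setminus B_\delta(x_0)$, for some $\delta>0$. Repeating the construction in $B_\delta(x_0)$, and so on, we obtain infinitely many fields with disjoint supports on which $Q$ is negative. Hence the Morse index is infinite.
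\end{proof}

\end{document}
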